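\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand\R{{\mathbb R}}
\newcommand\PP{{\mathbb P}}
\newcommand\EE{{\mathbb E}}
\newcommand\A{{\mathcal A}}
\newcommand\BB{{\mathcal B}}
\newcommand\FF{{\mathcal F}}
\newcommand\JJ{{\mathcal J}}
\newcommand\WW{{\mathcal W}}
\newcommand\eps{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{The Swiss cheese shape of the Wiener sausage\\ via action ground states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2001 van den Berg, Bolthausen and den Hollander computed the exponential cost for the Wiener sausage to have only a given fraction of its expected volume. They predicted that it then looks like a Swiss cheese, with a density described by a variational problem with two constraints. We prove this picture in every dimension $d\ge2$ and for every fraction in $(0,1)$. Through a Legendre-type duality with the action ground states of a nonlinear Schr\"odinger equation, we show that the optimal profile is unique, and we determine exactly when it loses mass. The rate function is analytic below this threshold and strictly convex in the plane. Finally, we prove that the conditioned sausage and its occupation measure converge, up to translations, to the predicted deterministic shapes.
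\end{abstract}

\noindent{\small AMS Subject Classification: 60F10, 60J65, 35Q55, 35A02.}
\smallskip

\noindent{\small Keywords: Wiener sausage, moderate deviations, ground states, action, mass constraint, uniqueness}

\section{Introduction and main results}

The subject of this paper is the shape of an unusually small \emph{Wiener sausage}
\[
W^a(t):=\{x\in\R^d:\ |x-B_s|\le a\text{ for some }s\in[0,t]\},
\]
where $a>0$, $d\ge2$ and $B$ is a standard Brownian motion started at the origin. It is classical (see \cite{Sp,BBH}) that $\EE|W^a(t)|\sim v_t$ as $t\to\infty$, where $v_t:=\kappa_at$ if $d\ge3$, with $\kappa_a$ the Newtonian capacity of a ball of radius $a$, and $v_t:=2\pi t/\log t$ if $d=2$. Set
\[
\ell=\ell_t:=v_t^{1/d},\qquad \tau=\tau_t:=t/\ell_t^2 .
\]
In this notation, van den Berg, Bolthausen and den Hollander \cite{BBH} proved that
\begin{equation}\label{BBH}
\lim_{t\to\infty}\frac1\tau\log\PP\big(|W^a(t)|\le u\,v_t\big)=-\frac12\chi(u)\qquad\forall u\in(0,1),
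\end{equation}
where
\begin{equation}\label{chi}
\chi(u):=\inf\Big\{\|\nabla\psi\|_2^2:\ \psi\in H^1(\R^d),\ \|\psi\|_2=1,\ \int_{\R^d}\big(1-e^{-\psi^2}\big)\le u\Big\}.
\end{equation}
Their interpretation of \eqref{BBH} is known as the \emph{Swiss cheese picture}. On the scale $\ell$, the conditioned path should spend its time according to the density $\psi^2$, and its sausage should cover a fraction $1-e^{-\psi^2(x)}$ of the space near $x$, where $\psi$ is a minimizer in \eqref{chi}. They showed that minimizers always exist if $d\le4$, while for $d\ge5$ they exist for small $u$ but not for $u$ close to $1$. The uniqueness of the minimizer and the behaviour of the conditioned path were left open.

For the much larger deviations studied by Donsker and Varadhan \cite{DV}, the optimal shape is a ball by the Faber--Krahn inequality, and results on the path go back to \cite{Sz,Bo}. Less is known in the regime \eqref{BBH}. For the range of a random walk, Asselah and Schapira \cite{AS} proved that a part of the conditioned path is localized. The closest work to ours is that of Erhard and Poisat \cite{EP}. For $d\ge3$ and deviations well below the mean, that is, for small $u$, they obtained uniqueness in \eqref{chi}. In that range they also proved the convergence, in the topology of \cite{MV}, of the empirical measure of a skeleton of the conditioned random walk. We know of no such result for general $u$.

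Here we settle both questions for all $d\ge2$ and $u\in(0,1)$. Let $\gamma(s):=s-1+e^{-s}$ and
\[
T(\psi):=\|\nabla\psi\|_2^2,\qquad M(\psi):=\|\psi\|_2^2,\qquad P(\psi):=\int_{\R^d}\gamma(\psi^2),\qquad F_\lambda:=P-\lambda M .
\]
The constraints in \eqref{chi} read $M=1$ and $P\ge1-u$. To allow for a loss of mass we relax them to
\[
\A_u:=\{\psi\in H^1(\R^d):\ M(\psi)\le1,\ P(\psi)\ge1-u\}.
\]
After a dilation, the Euler--Lagrange equation is the saturated nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
-\Delta\psi+\lambda\psi=\big(1-e^{-\psi^2}\big)\psi\quad\text{in }\R^d,
\end{equation}
with an unknown frequency $\lambda$. The relevant frequencies form the interval $\Lambda:=(0,1)$ if $d\le4$, and $\Lambda:=[0,1)$ if $d\ge5$.

\begin{definition}[Ground states]\mbox{}
\begin{itemize}
\item[1)] An \emph{optimal profile} at $u\in(0,1)$ is a minimizer of $T$ on $\A_u$.
\item[2)] An \emph{action ground state} at $\lambda\in\Lambda$ is a nonzero $H^1$ solution of \eqref{nls} whose action $T-F_\lambda$ is minimal among such solutions. This minimal value is denoted by $\JJ(\lambda)$.
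\end{itemize}
\end{definition}

For each $\lambda\in\Lambda$ there is exactly one positive radial action ground state $Q_\lambda$ (see Section \ref{sec:unique}). This alone does not give uniqueness in \eqref{chi}, because two minimizers could have different frequencies. Our first result rules this out.

\begin{theorem}\label{THM:unique}
For every $d\ge2$ and $u\in(0,1)$ there is an optimal profile $\psi_u$, and it is unique up to sign and translations. It is a dilate of $Q_{\lambda(u)}$ for a unique $\lambda(u)\in\Lambda$, and $T(\psi_u)=\chi(u)$. Setting $u_d:=1$ if $d\le4$ and $u_d:=1-P(Q_0)/M(Q_0)\in(0,1)$ if $d\ge5$, one has
\[
M(\psi_u)=1\quad\text{if }u\le u_d,\qquad M(\psi_u)=\frac{1-u}{1-u_d}\quad\text{if }u>u_d .
\]
In particular, the infimum in \eqref{chi} is attained if and only if $u\le u_d$, and then only by the functions $\pm\psi_u(\cdot-y)$, $y\in\R^d$.
\end{theorem}

The idea of the proof comes from the work of Dovetta, Serra and Tilli \cite{DST} on action and energy ground states (see also Jeanjean and Lu \cite{JL} for general nonlinearities on $\R^d$). They compare the problem at fixed frequency with the problem at fixed mass through a Legendre--Fenchel inequality. Its equality case shows that a single common minimizer forces all action ground states at that frequency to have the same mass. With the two constraints of \eqref{chi}, the same mechanism works in the opposite direction: every action ground state has a dilate that is an optimal profile, and this forces all optimal profiles at that $u$ to have the same frequency.

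The duality also describes the rate function.

\begin{theorem}\label{THM:rate}
For every $u\in(0,1)$ one has $\chi(u)=\JJ(1-u)$ if $d=2$, and
\begin{equation}\label{dual}
\chi(u)=\max_{\lambda\in\Lambda,\ \lambda\le1-u}\Big(\frac{d\,(1-u-\lambda)}{d-2}\Big)^{1-\frac2d}\Big(\frac d2\,\JJ(\lambda)\Big)^{\frac2d}\qquad\text{if }d\ge3.
\end{equation}
Moreover,
\begin{itemize}
\item[(i)] $\chi$ is of class $C^1$ on $(0,1)$ and real analytic on $(0,u_d)$, where $\chi'(u)=-M(Q_{\lambda(u)})^{2/d}$;
\item[(ii)] if $d=2$, then $\chi''>0$ on $(0,1)$.
\end{itemize}
\end{theorem}

We now return to the path. Consider the rescaled sausage and occupation measure
\[
\WW_t:=\ell^{-1}W^a(t),\qquad \mu_t:=\frac1t\int_0^t\delta_{B_s/\ell}\,ds .
\]
Let $\Phi$ be the set of $1$--Lipschitz functions $\phi:\R^d\to[0,1]$ supported in some translate of $[0,1]^d$. For a signed measure $\nu$ put $\|\nu\|_*:=\sup_{\phi\in\Phi}|\int\phi\,d\nu|$, identifying densities with measures. Convergence in $\|\cdot\|_*$ of positive measures implies vague convergence, and hence weak convergence if the measures and their limit are probabilities.

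\begin{theorem}\label{THM:shape}
Let $d\ge2$, $a>0$ and $u\in(0,1)$, and set
\[
D_t:=\inf_{y\in\R^d}\Big(\big\|\mu_t-\psi_u^2(\cdot-y)\big\|_*+\big\|\mathbf 1_{\WW_t}-\big(1-e^{-\psi_u^2(\cdot-y)}\big)\big\|_*\Big).
\]
For every $\eta>0$ there exists $c>0$ such that, for all large $t$,
\[
\PP\big(D_t>\eta\ \big|\ |W^a(t)|\le u\,v_t\big)\le e^{-c\tau}.
\]
\end{theorem}

Thus the conditioned path builds exactly one Swiss cheese, of deterministic shape. If $d\ge5$ and $u>u_d$, it spends only a fraction $(1-u)/(1-u_d)$ of its time there. The remaining time is spread so thinly that no other region of size $\ell$ receives a positive fraction of it.

\begin{remark}
By Theorem \ref{THM:rate}, the inflection points of $\chi$ in $(0,u_d)$ correspond to the local extrema of $\lambda\mapsto M(Q_\lambda)$. We do not determine their number when $d\ge3$.
\end{remark}

Section \ref{sec:unique} contains the proof of Theorem \ref{THM:unique} and a stability property of $\psi_u$. Section \ref{sec:rate} deals with the rate function, and Theorem \ref{THM:shape} is proved in Section \ref{sec:shape}.

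\medskip
\noindent\textbf{Notation.} Functions are real valued and $\langle\cdot,\cdot\rangle$ is the $L^2$ pairing. A \emph{dilate} of $\psi$ is a function $\psi(c\,\cdot)$ with $c>0$. We write $p:=2+4/d$ and, if $d\ge3$, $\theta:=d/(d-2)$. The density of $B_s$ is $\mathsf p_s$.

\section{Preliminaries and proof of Theorem \ref{THM:unique}}\label{sec:unique}

We write \eqref{nls} as $-\Delta\psi=f(\psi)$, with $f(s):=(1-\lambda-e^{-s^2})s$. Since $2<p\le4$, we have $0\le\gamma(s^2)\le|s|^p$ and $|\frac{d}{ds}\gamma(s^2)|\le2|s|^{p-1}$. Hence $P$ is continuous on $L^p$ and, by the Gagliardo--Nirenberg inequality,
\begin{equation}\label{GN}
P(\psi)\le\|\psi\|_p^p\le C\,T(\psi)M(\psi)^{2/d}.
\end{equation}

We start with uniqueness at fixed frequency. For $\lambda>0$ this is a case of a theorem of McLeod. For $\lambda=0$ we include a proof, which follows the method of Erbe and Tang \cite{ET} (see also \cite{Ta}).

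\begin{lemma}\label{lem:ode}
Let $\lambda\ge0$. If $\lambda\notin\Lambda$, then \eqref{nls} has no positive radial nonincreasing solution in $H^1$. If $\lambda\in(0,1)$, it has at most one positive radial solution vanishing at infinity. If $\lambda=0$ and $d\ge5$, it has at most one positive radial nonincreasing solution in $\dot H^1$, and this solution belongs to $H^1$.
\end{lemma}

\begin{proof}
\emph{Step 1: $\lambda\notin\Lambda$.} Testing \eqref{nls} with a solution $Q$ shows that $\lambda<1$. If $\lambda=0$, then $-r^{d-1}Q'$ is positive and increasing, so $-Q'\ge cr^{1-d}$ for $r\ge1$. This contradicts $Q>0$ if $d=2$, and $Q\in L^2$ if $d=3,4$.

\medskip\noindent\emph{Step 2: $\lambda\in(0,1)$.} Here $f'(0)<0$, and $f$ has a single positive zero $s_*$, with $f<0$ on $(0,s_*)$, $f>0$ on $(s_*,\infty)$ and $f'(s_*)>0$. For such $f$, McLeod's theorem \cite{McL} gives uniqueness in every dimension $d\ge2$, provided that for each $\bar s>s_*$ there is $c(\bar s)>1$, continuous in $\bar s$, such that
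\begin{equation}\label{mcl}
sf'(s)-c(\bar s)f(s)\quad\text{is positive on }(0,\bar s)\text{ and negative on }(\bar s,\infty).
\end{equation}
Take
\[
c(s):=\frac{sf'(s)}{f(s)}=1+\frac{2s^2}{(1-\lambda)e^{s^2}-1}.
\]
The function $x\mapsto((1-\lambda)e^x-1)/x$ is strictly increasing on $(0,\infty)$, because $(1-x)e^x\le1$. So $c$ is strictly decreasing and larger than $1$ on $(s_*,\infty)$, while $c<1$ on $(0,s_*)$. This gives \eqref{mcl}.

\medskip\noindent\emph{Step 3: decay for $\lambda=0$, $d\ge5$.} A nonincreasing solution $Q\in\dot H^1$ is $O(r^{-\sigma})$ with $\sigma=(d-2)/2>1$. Moreover
\[
-r^{d-1}Q'(r)=\int_0^rf(Q(x))\,x^{d-1}dx,\qquad 0<f(s)\le s^3 .
\]
Hence a bound $O(r^{-\sigma})$ with $3\sigma\ne d$ improves to $O(r^{-\min\{d-2,\,3\sigma-2\}})$. After finitely many steps (lowering $\sigma$ slightly if $3\sigma=d$) we reach $Q=O(r^{2-d})$. Therefore $Q\in L^2$, and $r^{d-1}|Q'|$ increases to a finite positive limit.

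\medskip\noindent\emph{Step 4: uniqueness for $\lambda=0$, $d\ge5$.} Let $\alpha:=Q(0)$. For $s\in(0,\alpha)$ let $r(s)$ be the inverse of $Q$, and set $y(s):=|Q'(r(s))|$ and $\omega:=r^{d-1}y$. With primes now denoting derivatives in $s$,
\begin{equation}\label{inv}
r'=-\frac1y,\qquad \frac{\omega'}{\omega}=-\frac{f}{y^2},\qquad \Big(\frac{y^2}2\Big)'=(d-1)\frac yr-f .
\end{equation}
Let $G(s):=\gamma(s^2)/2$ be the primitive of $f$, and define
\[
\Pi:=r^d(y^2+2G)-2d\,\frac Gf\,\omega,\qquad b(s):=2d\,\frac{G(s)}{f(s)}-(d-2)s .
\]
By \eqref{inv}, $\Pi'=-b'\omega$. Clearly $\Pi(\alpha^-)=0$, and $\Pi(0^+)=0$ by Step 3. With $x=s^2$,
\[
\frac{2G(s)}{sf(s)}=\frac1{1-e^{-x}}-\frac1x,
\]
which increases strictly from $1/2$ to $1$, since $2\sinh(x/2)>x$. So $b(s)/s$ increases from $2-d/2<0$ to $2$. There is thus $s_1$ such that $b<0$ on $(0,s_1)$ and $b'>0$ on $(s_1,\infty)$. It follows that $\Pi>0$ on $(0,\alpha)$, because $\omega'<0$ and
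\[
\Pi(s)=\int_s^\alpha b'\omega\quad\text{for }s\ge s_1,\qquad \Pi(s)=-b(s)\omega(s)+\int_0^sb\,\omega'\quad\text{for }s<s_1 .
\]

Suppose that there are two solutions, with $\alpha_1<\alpha_2$. Let $(s_0,\alpha_1)$, with $s_0\ge0$, be the maximal interval ending at $\alpha_1$ on which $y_1<y_2$. There $(\omega_1/\omega_2)'<0$ by \eqref{inv}, so the function $Z:=\Pi_1-(\omega_1/\omega_2)\Pi_2$ satisfies
\[
Z'=-(\omega_1/\omega_2)'\,\Pi_2>0,\qquad Z(\alpha_1^-)=0 .
\]
Thus $Z(s_0^+)<0$. Since $Z(0^+)=0$ by Step 3, we must have $s_0>0$. At $s_0$ we then have $y_1=y_2$ and $(y_1^2-y_2^2)'\le0$, so $r_1\ge r_2$ by \eqref{inv}. This gives $Z(s_0)=(y_1^2+2G)\,r_1^{d-1}(r_1-r_2)\ge0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:action}
For every $\lambda\in\Lambda$ there is exactly one positive radial action ground state $Q_\lambda$. It is nonincreasing and satisfies
\begin{equation}\label{poho}
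F_\lambda(Q_\lambda)=\frac{d-2}d\,T(Q_\lambda),\qquad\JJ(\lambda)=\frac2d\,T(Q_\lambda).
\end{equation}
For every $\varphi\in H^1\setminus\{0\}$,
\begin{align}
&F_\lambda(\varphi)\le K(\lambda)\,T(\varphi)^\theta,\quad K(\lambda):=\tfrac1\theta\big(\tfrac d2\JJ(\lambda)\big)^{-\frac2{d-2}},&&\text{if }d\ge3,\label{in3}\\
&F_\lambda(\varphi)\ge0\ \Longrightarrow\ T(\varphi)\ge T(Q_\lambda),&&\text{if }d=2.\label{in2}
\end{align}
Equality holds in \eqref{in3}, or in the conclusion of \eqref{in2}, exactly when $\varphi$ is a dilate of $Q_\lambda$ up to sign and translations.
\end{lemma}

\begin{proof}
The function $f$ is odd and smooth, it grows linearly, and its primitive is positive somewhere. Moreover, either $f'(0)<0$, or $d\ge5$ and $f(s)=o(|s|^{(d+2)/(d-2)})$ as $s\to0$. Consider the minimization of $T$ over nonzero functions in $H^1$ (in $\dot H^1$ if $\lambda=0$) under the constraint $F_\lambda=1$ if $d\ge3$, and $F_\lambda=0$ if $d=2$. Under the above conditions, it is known \cite{BL,BGK,BJM} that minimizers exist, that up to dilations they coincide with the least action solutions, and that these satisfy the Pohozaev identity \eqref{poho}. Up to sign and translations they are positive, radial and nonincreasing \cite{BJM}.

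Lemma \ref{lem:ode} now gives uniqueness, and also $Q_0\in H^1$. Inequality \eqref{in3} and its equality case follow by scaling. If $d=2$ and $F_\lambda(\varphi)>0$, then $F_\lambda(c\varphi)=0$ for some $c\in(0,1)$, whence $T(\varphi)>T(c\varphi)\ge T(Q_\lambda)$. This proves \eqref{in2} and its equality case.
\end{proof}

The next proposition links the two minimization problems. It is the counterpart of the rigidity statement in \cite{DST}.

\begin{proposition}\label{prop:rigid}
Let $\lambda\in\Lambda$, and let $\psi$ be a dilate of $Q_\lambda$ with $M(\psi)\le1$ and $\lambda(1-M(\psi))=0$. Then the optimal profiles at $u:=1-P(\psi)$ are exactly the functions $\pm\psi(\cdot-y)$, $y\in\R^d$.
\end{proposition}

\begin{proof}
As $0<P(\psi)<M(\psi)$, we have $u\in(0,1)$ and $\psi\in\A_u$. It suffices to show that every $\varphi\in\A_u$ with $T(\varphi)\le T(\psi)$ has the stated form. By the definition of $\A_u$,
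\begin{equation}\label{chain}
F_\lambda(\varphi)\ge P(\varphi)-\lambda\ge1-u-\lambda=F_\lambda(\psi).
\end{equation}
If $d\ge3$, then also
\[
F_\lambda(\varphi)\le K(\lambda)T(\varphi)^\theta\le K(\lambda)T(\psi)^\theta=F_\lambda(\psi),
\]
so $\varphi$ gives equality in \eqref{in3}. If $d=2$, then $F_\lambda(\psi)=0$ and $T(\psi)=T(Q_\lambda)$, so $\varphi$ gives equality in \eqref{in2}. In both cases $\varphi$ is a dilate of $Q_\lambda$ up to sign and translations, and $F_\lambda(\varphi)=F_\lambda(\psi)$. Then \eqref{chain} yields $P(\varphi)=1-u=P(\psi)$, which determines the dilation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:unique}]
\emph{Step 1: $\inf_{\A_u}T=\chi(u)$.} One inequality is trivial. If $\psi\in\A_u$, then $(\psi^2+(1-M(\psi))\mathsf p_s)^{1/2}$ is admissible in \eqref{chi}, because $\gamma$ is increasing. By the convexity inequality for gradients \cite[Theorem 7.8]{LL}, its Dirichlet integral is at most $T(\psi)+T(\sqrt{\mathsf p_s})$, which tends to $T(\psi)$ as $s\to\infty$.

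\medskip\noindent\emph{Step 2: existence and uniqueness.} The set $\A_u$ contains every function of mass $1$ whose support has measure at most $u$. By rearrangement there is a minimizing sequence of nonnegative radial nonincreasing functions. Since radial $H^1$ embeds compactly in $L^p$, a weak limit $\psi$ of this sequence is an optimal profile.

By the Fritz John multiplier rule there are $c_0,c_1,c_2\ge0$, not all zero, such that
\[
-c_0\Delta\psi+c_1\psi=c_2\big(1-e^{-\psi^2}\big)\psi,\qquad c_1\big(1-M(\psi)\big)=c_2\big(P(\psi)-1+u\big)=0 .
\]
If $c_0=0$, then $\psi$ takes at most two values, which is impossible in $H^1\setminus\{0\}$. So we can take $c_0=1$, and testing with $\psi$ gives $c_2>0$. By the strong maximum principle $\psi>0$. Thus a dilate of $\psi$ is a positive solution of \eqref{nls} with $\lambda=c_1/c_2\ge0$. By Lemmas \ref{lem:ode}--\ref{lem:action}, $\lambda\in\Lambda$ and this solution is $Q_\lambda$. As $P(\psi)=1-u$ and $\lambda(1-M(\psi))=0$, Proposition \ref{prop:rigid} shows that $\psi_u:=\psi$ is the only optimal profile, up to sign and translations. The frequency $\lambda(u):=\lambda$ is determined by $\psi_u$, since $\psi_u$ and $(1-e^{-\psi_u^2})\psi_u$ are linearly independent. For later use we record that
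\begin{equation}\label{active}
P(\psi_u)=1-u,\qquad F_{\lambda(u)}(\psi_u)=1-u-\lambda(u).
\end{equation}

\noindent\emph{Step 3: the mass.} If $\lambda(u)>0$, then $M(\psi_u)=1$. If $\lambda(u)=0$, then $d\ge5$ and, $P/M$ being invariant under dilations, $1-u=(1-u_d)M(\psi_u)$. In particular $u\ge u_d$. Conversely, if $u\ge u_d$, then Proposition \ref{prop:rigid} applies to the dilate of $Q_0$ of mass $(1-u)/(1-u_d)$ and shows that $\lambda(u)=0$. Finally, by Step 1, the minimizers in \eqref{chi} are the optimal profiles of mass $1$.
\end{proof}

The same inequalities prevent minimizing sequences from splitting.

\begin{proposition}\label{prop:stab}
Let $u\in(0,1)$ and $\eta>0$. There exists $\zeta>0$ such that, if $M(\psi)\le1$, $T(\psi)\le\chi(u)+2\zeta$ and $P(\psi)\ge1-u-3\zeta$, then $\|\psi^2-\psi_u^2(\cdot-y)\|_{p/2}\le\eta$ for some $y\in\R^d$.
\end{proposition}

\begin{proof}
Let $\psi_n$ satisfy the assumptions with $\zeta_n\to0$. It is enough to show that, up to subsequences and translations, $\psi_n$ converges in $L^p$ to an optimal profile. By \eqref{GN}, $\|\psi_n\|_p$ is bounded away from zero. By Lions' lemma \cite[Lemma I.1]{Li} we can then assume that $\psi_n\to\psi\ne0$ weakly in $H^1$ and a.e. Set $\varphi_n:=\psi_n-\psi$ and $\lambda:=\lambda(u)$, and assume that $T(\varphi_n)\to T_\infty$. Weak convergence and the Brezis--Lieb lemma \cite{BrL} give
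\[
T(\psi)+T_\infty\le\chi(u),\qquad F_\lambda(\psi)+\liminf_nF_\lambda(\varphi_n)\ge1-u-\lambda .
\]
If $d\ge3$, then $1-u-\lambda=K(\lambda)\chi(u)^\theta$ by \eqref{active}, so \eqref{in3} yields
\[
T(\psi)^\theta+T_\infty^\theta\ge\chi(u)^\theta\ge(T(\psi)+T_\infty)^\theta .
\]
As $\theta>1$ and $T(\psi)>0$, we get $T_\infty=0$. If $d=2$, then $1-u-\lambda=0$ and $T_\infty<\chi(u)=T(Q_\lambda)$. By \eqref{in2}, $F_\lambda(\varphi_n)\le0$ for large $n$. Hence $F_\lambda(\psi)\ge0$, so $T(\psi)\ge\chi(u)$ and again $T_\infty=0$. In both cases $\psi_n\to\psi$ in $L^p$ by \eqref{GN}, and $\psi$ is an optimal profile.
\end{proof}

\section{Proof of Theorem \ref{THM:rate}}\label{sec:rate}

Fix $\lambda\in(0,1)$ and write $Q:=Q_\lambda$, $R:=x\cdot\nabla Q$ and $L:=-\Delta-f'(Q)$. The function $Q$ is smooth and decays exponentially with its derivatives. Also $R<0$ away from the origin, since $Q'\le0$ solves a linear second order ODE and cannot have a double zero. We have
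\begin{equation}\label{LR}
LR=2f(Q),\qquad LQ=f(Q)-Qf'(Q)=-2Q^3e^{-Q^2}.
\end{equation}
Since $Q$ minimizes $T$ among nonzero functions on its level set of $F_\lambda$, the form of $L$ is nonnegative on $f(Q)^\perp$. Hence, for $\varphi\in H^1$,
\begin{equation}\label{hess}
\langle\varphi,f(Q)\rangle=0\ \Longrightarrow\ \langle L\varphi,\varphi\rangle\ge0,\ \text{ with equality only if }L\varphi\in\R f(Q).
\end{equation}
The following lemma uses an oscillation argument of the type found in \cite{Kw,McL}.

\begin{lemma}\label{lem:branch}
The map $\lambda\mapsto Q_\lambda$ is real analytic from $(0,1)$ to $H^j(\R^d)$ for every $j$. Its derivative $z:=\partial_\lambda Q_\lambda$ satisfies $Lz=-Q$ and $z(0)>0$.
\end{lemma}

\begin{proof}
Let $w(r)$, $r>0$, be the radial solution of $Lw=0$ that decays exponentially at infinity. It is unique up to a factor, which we choose so that $w>0$ for large $r$. As $r\to0$, we have $r^{d-1}w\to0$, and $|\mathbb S^{d-1}|\,r^{d-1}w'$ has a finite limit $A$. By Green's formula,
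\begin{equation}\label{green}
\langle L\varphi,w\rangle=-A\,\varphi(0)
\end{equation}
for all radial $\varphi\in C^2(\R^d)$ that are bounded with their first two derivatives. Taking $\varphi=R$ gives $\langle f(Q),w\rangle=0$.

We claim that $w$ has exactly one zero $r_0$. If it had none, the form of $L$ would be nonnegative on $C_c^\infty(\R^d\setminus\{0\})$, hence on $H^1$, whereas $\langle LQ,Q\rangle<0$. Suppose that it has two zeros $r_1<r_2$. Some nontrivial combination $\varphi$ of $w\mathbf 1_{(r_1,r_2)}$ and $w\mathbf 1_{(r_2,\infty)}$ is orthogonal to $f(Q)$, and $\langle L\varphi,\varphi\rangle=0$. By \eqref{hess}, $\varphi$ is smooth. This is impossible, because the zeros of $w$ are simple and $\varphi$ vanishes near the origin.

Thus $w<0$ on $(0,r_0)$ and $w>0$ on $(r_0,\infty)$. Green's formula on $\{r>r_0\}$ gives
\[
2\int_{\{r>r_0\}}f(Q)\,w=-|\mathbb S^{d-1}|\,r_0^{d-1}R(r_0)\,w'(r_0)>0 .
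\]
So $f(Q)$ is positive somewhere in $\{r>r_0\}$, and $\bar s:=Q(r_0)>s_*$. By \eqref{green}, \eqref{LR} and \eqref{mcl},
\[
A\,Q(0)=\langle Qf'(Q)-f(Q),w\rangle=\langle Qf'(Q)-c(\bar s)f(Q),w\rangle>0 .
\]
Hence $A>0$. In particular $w$ is singular at the origin, and $L$ has no radial kernel.

For $j>d/2$, the map $(\lambda,\psi)\mapsto-\Delta\psi-f(\psi)$ is analytic from $\R\times H^{j+2}_{\rm rad}$ to $H^j_{\rm rad}$. Its differential $L$ is an injective compact perturbation of $-\Delta+\lambda$, hence invertible. The implicit function theorem provides a local analytic branch of solutions $\psi$ through $Q$. Along it, $-\lambda$ is an eigenvalue of $-\Delta-(1-e^{-\psi^2})$. At $Q$ this eigenvalue is the lowest one, and it is simple and isolated, so it remains the lowest one nearby. The branch is therefore positive, and it coincides with $Q_\lambda$ by Lemma \ref{lem:ode}.

Differentiating \eqref{nls} gives $Lz=-Q$. Since $f(s)/s$ is increasing and $f(\bar s)>0$, \eqref{green} yields
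\[
A\,z(0)=\langle Q,w\rangle=\Big\langle Q-\frac{\bar s}{f(\bar s)}f(Q),\,w\Big\rangle>0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:rate}]
\emph{Step 1: duality.} If $d=2$, then \eqref{poho} and \eqref{active} give $\lambda(u)=1-u$ and $\chi(u)=\JJ(1-u)$. If $d\ge3$, then for every $\lambda\in\Lambda$
\[
1-u-\lambda\le F_\lambda(\psi_u)\le K(\lambda)\chi(u)^\theta,
\]
with equalities for $\lambda=\lambda(u)$. Thus $\chi(u)^\theta=\max_{\lambda\in\Lambda}(1-u-\lambda)/K(\lambda)$, which is \eqref{dual}.

In particular, for $d\ge3$ the function $\chi^\theta$ is convex, and $-1/K(\lambda(u))$ is a subgradient at $u$. Now $K(\lambda)=\max_{\varphi\ne0}F_\lambda(\varphi)/T(\varphi)^\theta$ is a maximum of strictly decreasing affine functions, so it is strictly decreasing and continuous on $\Lambda$. By the monotonicity of subgradients, $u\mapsto\lambda(u)$ is nonincreasing. It maps $(0,1)$ onto $\Lambda$ by Proposition \ref{prop:rigid}, so it is continuous. Having a continuous selection of subgradients, $\chi^\theta$ is $C^1$ on $(0,1)$, and so is $\chi>0$.

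\medskip\noindent\emph{Step 2: analyticity.} Let $d\ge2$, and write $T,M,P$ for the values of the functionals at $Q_\lambda$. By Proposition \ref{prop:rigid} and the proof of Theorem \ref{THM:unique}, $u\mapsto\lambda(u)$ is a bijection from $(0,u_d)$ to $(0,1)$. Its inverse $U$ satisfies
\begin{equation}\label{U}
U(\lambda)=1-\frac PM=1-\lambda-\frac{d-2}{d}\,\frac TM,\qquad \chi(U(\lambda))=T\,M^{\frac2d-1}.
\end{equation}
Both expressions are analytic by Lemma \ref{lem:branch}, so it suffices to show that $U'\ne0$. As $\langle Q,R\rangle=-dM/2\ne0$, there is $c\in\R$ such that $\varphi:=z+cR$ is orthogonal to $Q$. Since $P/M$ is invariant under dilations, $U'(\lambda)=-2\langle f(Q),\varphi\rangle/M$. If this vanished, $\varphi$ would be orthogonal to both $f(Q)$ and $L\varphi=-Q+2cf(Q)$. By \eqref{hess}, $Q$ would then be a multiple of $f(Q)$, which is false.

Since $Q_\lambda$ is a critical point of the action, $\JJ'(\lambda)=M$, that is, $T'=dM/2$. Differentiating \eqref{U} then gives $(TM^{2/d-1})'=-M^{2/d}\,U'$, and (i) follows.

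\medskip\noindent\emph{Step 3: convexity for $d=2$.} Here $\chi''(u)=M'(\lambda)=2\langle Q,z\rangle$ with $\lambda=1-u$. If $\Omega$ is a component of $\{z>0\}$, then
\[
\langle L(z\mathbf 1_\Omega),z\mathbf 1_\Omega\rangle=-\int_\Omega Qz<0 .
\]
By \eqref{hess} there is only one such component, and it contains the origin by Lemma \ref{lem:branch}. Suppose that $\langle Q,z\rangle=0$. Then this component is a disc, of radius $r_1$ say. Set $H:=(1+Q^2)e^{-Q^2}$, a strictly increasing function of $r$. By \eqref{LR}, $L(R+Q)=2(1-\lambda-H)Q$. Therefore
\[
0=-\langle Q,R+Q\rangle=\langle z,L(R+Q)\rangle=2\big\langle z,(H(r_1)-H)Q\big\rangle>0,
\]
a contradiction. So $\chi''$ has constant sign. Finally, by $1-e^{-s}\ge s/(1+s)$, the Cauchy--Schwarz inequality and \eqref{GN},
\[
u\ge\int_{\R^2}\frac{\psi_u^2}{1+\psi_u^2}\ge\frac1{1+\|\psi_u\|_4^4}\ge\frac1{1+C\chi(u)} .
\]
Hence $\chi(u)\to+\infty$ as $u\to0$, and $\chi$ cannot be concave.
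\end{proof}

\section{Application to the Wiener sausage}\label{sec:shape}

In this section we prove Theorem \ref{THM:shape}. As in \cite{BBH,EP}, we compare the sausage with a skeleton of the path. We do so through a Doob decomposition, a device used for the range of a random walk in \cite{AS}. To stay in $\R^d$ without any compactification, we combine union bounds over finite nets, in the spirit of \cite{DV}, with Maurey's sampling argument \cite{Pi}.

\subsection{The smoothed skeleton}

The process $\beta_s:=B_{s\ell^2}/\ell$ is a standard Brownian motion. The measure $\mu_t$ is its normalized occupation measure on $[0,\tau]$, and $\WW_t$ is its sausage of radius $\delta:=a/\ell$ up to time $\tau$. Fix $\eps\in(0,1/4)$. All statements below are meant for $t$ large, depending on $\eps$ and on the other fixed parameters. Constants $C$ depend only on $d$, and constants $C_\eps$ only on $d$ and $\eps$.

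Let $n:=\lfloor\tau/\eps\rfloor$ and $\FF_i:=\sigma(\beta_s:s\le i\eps)$. For $1\le i\le n$, put $x_i:=\beta_{(i-1)\eps}$, and let $W_i\subset\WW_t$ be the closed $\delta$--neighbourhood of $\{\beta_s:(i-1)\eps+\eps^2\le s\le i\eps\}$. Define
\[
q(x):=\PP(x\in W_1),\qquad m:=\int_{\R^d}q=\EE|W_1|,\qquad k:=\frac qm,\qquad\rho:=\frac1n\sum_{i=1}^nk(\cdot-x_i).
\]
Thus $k$ is a radial probability density, $\rho$ is a random probability density, and $\PP(x\in W_i\,|\,\FF_{i-1})=q(x-x_i)$.

\begin{lemma}\label{lem:k}
One has
\[
1-2\eps\le nm\le1,\qquad\EE|W_1|^2\le Cm^2,\qquad\int_{\R^d}|x|\,k(x)\,dx\le C\sqrt\eps,\qquad\|k\|_{H^1}\le C_\eps .
\]
\end{lemma}

\begin{proof}
Let $s:=\eps-\eps^2$. By scaling, $m=\EE|W^a(s\ell^2)|/v_t\sim v_{s\ell^2}/v_t\sim s/\tau$, so $nm\to1-\eps$.

Let $V^\delta$ be the sausage of radius $\delta$ of $\beta$ on $[0,s]$, whose volume has the law of $|W_1|$. The strong Markov property, at the first time the path comes within distance $\delta$ of $\{x,y\}$, gives
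\[
\PP(x,y\in V^\delta)\le\big(\PP(x\in V^\delta)+\PP(y\in V^\delta)\big)\,\PP(x-y\in V^{2\delta}).
\]
Integrating, $\EE|W_1|^2\le2m\,\EE|V^{2\delta}|\le Cm^2$, because $V^{2\delta}$ is covered by $C$ translates of $V^\delta$. The third bound follows from the second and the Cauchy--Schwarz inequality, as $\int|x|q\le\EE\big[|W_1|(\delta+\sup_{[0,\eps]}|\beta|)\big]$. Finally, by the Markov property at time $\eps^2$, $k$ is the convolution of $\mathsf p_{\eps^2}$ with a probability density.
\end{proof}

We measure distances between densities with the norm
\[
\|g\|_\sharp:=\sup_{h\in\BB}\langle h,g\rangle,\qquad\BB:=\{h:\ \|h\|_1\le1,\ \|h\|_\infty\le1\}.
\]
It depends only on $|g|$, and $\|g\|_*\le\|g\|_\sharp\le\|g\|_r$ for every $r\in[1,\infty]$. Let $\Gamma(\sigma):=\int\gamma(\sigma)$, so that $P(\psi)=\Gamma(\psi^2)$. Since $|\gamma(s)-\gamma(s')|\le\min\{1,s+s'\}\,|s-s'|$ for $s,s'\ge0$, we have
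\begin{equation}\label{lip}
|\Gamma(\sigma)-\Gamma(\sigma')|\le2\|\sigma-\sigma'\|_\sharp\qquad\text{for all }\sigma,\sigma'\ge0\text{ with integral at most }1 .
\end{equation}
The complement of the event $\mathcal G:=\{\sup_{[0,\tau]}|\beta|\le\tau^2\}$ has probability at most $Ce^{-\tau^3/C}$, which is negligible in all that follows.

\begin{lemma}\label{lem:net}
For every $\xi>0$ there is a deterministic family $\mathcal N_\xi$ of probability densities in $L^2$, of cardinality at most polynomial in $\tau$, such that on $\mathcal G$ one has $\|\rho-\sigma\|_\sharp\le\xi$ for some $\sigma\in\mathcal N_\xi$.
\end{lemma}

\begin{proof}
Given the path, draw $y_1,\dots,y_J$ independently and uniformly from the list $x_1,\dots,x_n$. The mean value of $\|\rho-\frac1J\sum_jk(\cdot-y_j)\|_2^2$ is at most $\|k\|_2^2/J$. So, for some $J=J(\eps,\xi)$, there is a choice of the $y_j$ for which this $L^2$ distance is at most $\xi/2$. Since $\|\nabla k\|_2\le C_\eps$, moving each $y_j$ to the nearest point of a lattice with small mesh, depending only on $d$, $\eps$ and $\xi$, adds at most $\xi/2$. On $\mathcal G$ this produces $O(\tau^{2dJ})$ possible densities.
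\end{proof}

\subsection{Two exponential estimates}

The first estimate says that $\rho$ is close to the square of a function with controlled Dirichlet integral.

\begin{lemma}\label{lem:ld}
Let $0<I'<I$ and $\eta>0$, and let $\mathcal C:=\{\psi^2:\ M(\psi)\le1,\ T(\psi)\le I\}$. For all sufficiently small $\eps$,
\[
\limsup_{t\to\infty}\frac1\tau\log\PP\big(\operatorname{dist}_\sharp(\rho,\mathcal C)\ge\eta\big)\le-\frac{I'}2 .
\]
\end{lemma}

\begin{proof}
Let $A:=I/\eta$ and choose $\xi\le\eta/4$ with $A\xi\le(I-I')/4$. For $\psi^2\in\mathcal C$, Lemma \ref{lem:k} gives $\|k*\psi^2-\psi^2\|_1\le C\sqrt\eps\,\|\nabla\psi^2\|_1\le C\sqrt{\eps I}$. We take $\eps$ so small that this is at most $\eta/4$, that $\eps A\le1$, and that $\eps A^2\le(I-I')/4$. By Lemma \ref{lem:net}, it suffices to bound the probability of
\[
\mathcal G_\sigma:=\mathcal G\cap\{\|\rho-\sigma\|_\sharp\le\xi\}
\]
uniformly over those $\sigma\in\mathcal N_\xi$ with $\operatorname{dist}_\sharp(\sigma,\mathcal C)\ge3\eta/4$.

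\medskip\noindent\emph{Step 1: choice of a potential.} For such $\sigma$, distinguishing the cases $T(\psi)>I$ and $T(\psi)\le I$, we find
\[
\inf_{M(\psi)\le1}\ \max_{h\in\BB}\Big(A\langle h,\sigma-k*\psi^2\rangle+\frac12T(\psi)\Big)\ge\frac I2 .
\]
The expression in brackets is a convex function of $\psi^2$ \cite[Theorem 7.8]{LL}. It is affine and weakly continuous in $h$, and $\BB$ is convex and weakly compact in $L^2$. By the minimax theorem \cite{Fan}, the infimum and the maximum can be exchanged. So there is $h\in\BB$ such that $V:=A\,k*h$ satisfies $|V|\le A$ and
\[
0\le E:=\sup_{M(\psi)\le1}\Big(\langle V,\psi^2\rangle-\frac12T(\psi)\Big)\le A\langle h,\sigma\rangle-\frac I2 .
\]
On $\mathcal G_\sigma$ it follows that
\begin{equation}\label{half}
\frac1n\sum_{i=1}^nV(x_i)=A\langle h,\rho\rangle\ge E+\frac I2-A\xi .
\end{equation}

\noindent\emph{Step 2: an exponential moment.} Consider the nonnegative self-adjoint operator $S:=e^{\eps\Delta/4}e^{\eps V}e^{\eps\Delta/4}$ on $L^2$. Let $\|\varphi\|_2=1$ and $\psi:=e^{\eps\Delta/4}\varphi$. By Plancherel's theorem and $(1+s)e^{-s}\le1$, we have $M(\psi)+\frac\eps2T(\psi)\le1$. Hence
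\[
\langle S\varphi,\varphi\rangle=\int e^{\eps V}\psi^2\le M(\psi)+\eps\langle V,\psi^2\rangle+\eps^2A^2\le1+\eps E+\eps^2A^2 .
\]
By the Markov property,
\[
\EE\Big[e^{\eps\sum_iV(x_i)};\ |\beta_{n\eps}|\le\tau^2\Big]
=e^{\eps V(0)}\big\langle\mathsf p_{\eps/2},\,S^{n-1}e^{\eps\Delta/4}\mathbf 1_{\{|x|\le\tau^2\}}\big\rangle
\le C_\eps\tau^de^{n\eps(E+\eps A^2)} .
\]
With \eqref{half} and Markov's inequality this gives $\PP(\mathcal G_\sigma)\le C_\eps\tau^de^{-n\eps I'/2}$. Since $n\eps/\tau\to1$, the lemma follows.
\end{proof}

The second estimate says that $\rho$ governs both the occupation measure and the sausage.

\begin{lemma}\label{lem:mart}
Let $I>0$ and $\eta\in(0,1)$. For all sufficiently small $\eps$, outside an event of probability at most $e^{-I\tau}$,
\begin{itemize}
\item[(i)] $\|\mu_t-\rho\|_*\le\eta$;
\item[(ii)] if $|\WW_t|\le1$, then for every $\phi$ such that $\phi\in\Phi$ or $1-\phi\in\Phi$,
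\begin{equation}\label{lower}
\int_{\WW_t}\phi\ \ge\ \int_{\R^d}\phi\,(1-e^{-\rho})-\eta .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: proof of (i).} The variables $\Theta_i:=\eps^{-1/2}\sup_{[(i-1)\eps,i\eps]}|\beta-x_i|$ are independent copies of $\sup_{[0,1]}|\beta|$. By Lemma \ref{lem:k},
\[
\|\mu_t-\rho\|_*\le\frac\eps\tau+\frac{\sqrt\eps}n\sum_{i=1}^n\Theta_i+C\sqrt\eps .
\]
The middle term exceeds $\eta/2$ with probability at most $\big(e^{-\eta/(2\sqrt\eps)}\,\EE e^{\Theta_1}\big)^n$. For small $\eps$ this is at most $e^{-n}\le e^{-2I\tau}$, and the other two terms add up to less than $\eta/2$.

\medskip\noindent\emph{Step 2: a supermartingale.} Fix $N\ge1$ with $e^{-N}\le\eta/4$. Let $\mathsf a_i$ be the indicator function of the complement of $W_1\cup\dots\cup W_i$, and set
\[
\Sigma_i:=\min\Big\{N,\ \sum_{j\le i}q(\cdot-x_j)\Big\},\qquad Y_i:=\mathsf a_i\,e^{\Sigma_i},\qquad 0\le i\le n .
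\]
Then $Y_0=1$, and $\Sigma_i$ is $\FF_{i-1}$--measurable. For a deterministic measurable $g:\R^d\to[0,1]$, put $Z_i:=\int_{W_i}g\,\mathsf a_{i-1}e^{\Sigma_i}$. Since $e^{\Sigma_i}-e^{\Sigma_{i-1}}\le e^{\Sigma_i}q(\cdot-x_i)$,
\[
\int g\,(Y_i-Y_{i-1})=\int g\,\mathsf a_{i-1}\big(e^{\Sigma_i}-e^{\Sigma_{i-1}}\big)-Z_i\le\EE[Z_i\,|\,\FF_{i-1}]-Z_i .
\]
We have $0\le Z_i\le e^N|W_i|$, so $\EE[Z_i^2\,|\,\FF_{i-1}]\le Ce^{2N}/n^2$ by Lemma \ref{lem:k}. From $e^{-x}\le1-x+x^2/2$ for $x\ge0$ we deduce, for every $s>0$,
\[
\EE\Big[e^{s(\EE[Z_i|\FF_{i-1}]-Z_i)}\,\Big|\,\FF_{i-1}\Big]\le\exp\big(Ce^{2N}s^2/n^2\big).
\]
Iterating in $i$, applying Markov's inequality and optimizing in $s$, we obtain
\begin{equation}\label{azuma}
\PP\Big(\int g\,(Y_n-1)>\frac\eta4\Big)\le\exp\Big(-\frac{\eta^2e^{-2N}}{C}\,n\Big).
\end{equation}
As $n\sim\tau/\eps$ and $N$ does not depend on $\eps$, this is at most $e^{-2I\tau}$ for small $\eps$.

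\medskip\noindent\emph{Step 3: proof of (ii).} Let $\xi:=\eta e^{-N}/16$. Let $\Phi'$ consist of the functions $\phi$ and $1-\phi$, where $\phi\in\Phi$ is zero or has support meeting $\{|x|\le2\tau^2\}$. By the Arzel\`a--Ascoli theorem, $\Phi'$ contains a $\xi$--net for the uniform norm with $O(\tau^{2d})$ elements. We apply \eqref{azuma} to all functions
\[
\tilde g=\tilde\phi\,e^{-\min\{N,\,nm\sigma\}},
\]
with $\tilde\phi$ in this net and $\sigma\in\mathcal N_\xi$. Their number is polynomial in $\tau$. We may therefore assume that $\mathcal G$ occurs and that $\int\tilde g\,(Y_n-1)\le\eta/4$ for all of them.

Let $|\WW_t|\le1$, $\phi\in\Phi'$ and $g:=\phi\,e^{-\Sigma_n}$. Since $\Sigma_n=\min\{N,nm\rho\}$, one of the functions $\tilde g$ satisfies $|g-\tilde g|\le\xi+|\rho-\sigma|$, with $\|\rho-\sigma\|_\sharp\le\xi$. Moreover $\|Y_n-1\|_\infty\le e^N$ and $\|Y_n-1\|_1\le|\WW_t|+e^N\int\Sigma_n\le2e^N$. Hence $\int|g-\tilde g|\,|Y_n-1|\le4e^N\xi=\eta/4$, and
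\[
\int\phi\,\big(1-e^{-\Sigma_n}\big)-\int\phi\,(1-\mathsf a_n)=\int g\,(Y_n-1)\le\frac\eta2 .
\]
Now $1-\mathsf a_n\le\mathbf 1_{\WW_t}$ and, for $\eps\le\eta/8$,
\[
\int\big|e^{-\Sigma_n}-e^{-\rho}\big|\le(1-nm)+e^{-N}\,|\{\rho>N\}|\le2\eps+e^{-N}\le\frac\eta2 .
\]
This proves \eqref{lower} for $\phi\in\Phi'$.

It remains to consider $\phi\in\Phi$ supported in $\{|x|>2\tau^2\}$. On $\mathcal G$ such a function vanishes on $\WW_t$, and $\int\phi\rho\le C/\tau^2$ by Lemma \ref{lem:k}. So \eqref{lower} holds for $\phi$. For $1-\phi$ it follows from the case of the constant function $1\in\Phi'$.
\end{proof}

\subsection{The limit shape}

\begin{proof}[Proof of Theorem \ref{THM:shape}]
Let $\eta\in(0,1)$, and let $\zeta\in(0,\eta)$ be given by Proposition \ref{prop:stab}. We apply Lemmas \ref{lem:ld} and \ref{lem:mart} with $I=\chi(u)+2\zeta$, $I'=\chi(u)+\zeta$, with $\zeta$ in place of $\eta$, and with a common small $\eps$. The union of the exceptional events has probability at most $e^{-(\chi(u)+\zeta)\tau/2+o(\tau)}$. By \eqref{BBH}, its conditional probability given $\{|\WW_t|\le u\}$ is at most $e^{-\zeta\tau/4}$ for large $t$. It is therefore enough to show that $D_t\le10\eta$ when $|\WW_t|\le u$ and no exceptional event occurs.

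In that case there is $\psi$ with $M(\psi)\le1$, $T(\psi)\le\chi(u)+2\zeta$ and $\|\rho-\psi^2\|_\sharp\le\zeta$. By \eqref{lower} with $\phi=1$,
\[
u\ge|\WW_t|\ge\int(1-e^{-\rho})-\zeta=1-\Gamma(\rho)-\zeta .
\]
Hence $P(\psi)\ge1-u-3\zeta$ by \eqref{lip}. Proposition \ref{prop:stab} then provides $y\in\R^d$ such that $\bar\rho:=\psi_u^2(\cdot-y)$ satisfies $\|\rho-\bar\rho\|_\sharp\le2\eta$. By Lemma \ref{lem:mart}(i), $\|\mu_t-\bar\rho\|_*\le3\eta$.

Next, $\Gamma(\bar\rho)=1-u$ by \eqref{active}, so \eqref{lip} gives
\[
\int(1-e^{-\rho})=1-\Gamma(\rho)\ge u-4\eta\ge|\WW_t|-4\eta .
\]
For $\phi\in\Phi$, applying \eqref{lower} to $1-\phi$ we deduce
\[
\int_{\WW_t}\phi=|\WW_t|-\int_{\WW_t}(1-\phi)\le\int\phi\,(1-e^{-\rho})+5\eta .
\]
Together with \eqref{lower} for $\phi$ itself, this shows that $\|\mathbf 1_{\WW_t}-(1-e^{-\rho})\|_*\le5\eta$. Finally, $\|e^{-\rho}-e^{-\bar\rho}\|_*\le\|\rho-\bar\rho\|_\sharp\le2\eta$. Thus $D_t\le10\eta$, and since $\eta$ is arbitrary the theorem is proved.
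\end{proof}

\end{document}
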